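\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{obs}{Observation}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\Qb{\bar{\mathbb{Q}}}
\def\bX{\mathbf{X}}
\def\bY{\mathbf{Y}}
\def\bG{\mathbf{G}}
\def\cG{\mathcal{G}}
\def\cO{\mathcal{O}}
\def\fq{\mathfrak{q}}
\def\fp{\mathfrak{p}}
\def\ra{\rightarrow}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Descent coverings, Tate--Shafarevich groups and the section conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

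\begin{document}
\maketitle

\begin{abstract}
We reduce the section conjecture for projective curves over number fields
to two conjectures about abelian varieties: the finiteness of
Tate--Shafarevich groups and the $p$-adic Schanuel conjecture for abelian
logarithms. These are shown to imply that every locally geometric section
comes from a rational point. The link is an unconditional study of
Chabauty's method on the $p^n$-descent coverings of a curve.
\end{abstract}

Let $X$ be a smooth, projective, geometrically connected curve of genus
$g\geq 2$ over a number field $F$. A point of $X(F)$ splits the sequence
$$1\ra \pi_1(\bar X)\ra \pi_1(X)\ra G_F\ra 1,$$
and the splitting is well defined up to conjugation by $\pi_1(\bar X)$.
Such splittings are called {\em geometric}. Grothendieck \cite{Gr} observed
that they determine their points, and conjectured that there are no others.

The conjecture has a local and a global part. A {\em Selmer section} is a
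continuous splitting $s$ whose restriction to the decomposition group of
each place $v$ comes from a point $x_v\in X(F_v)$. The local part says that
every section is a Selmer section. At real places this is a theorem of
Mochizuki \cite{Moc}, and at finite places it is the main result of the
recent preprint \cite{OAI}. The global part, which is our subject, says that
every Selmer section is geometric.

At the end of \cite{Kim}, Kim compares the section conjecture with the
finiteness of the Tate--Shafarevich group, and regards statements of the
latter kind as its linear counterparts. He proves that such statements imply
a dimension inequality for Selmer varieties, and with it the finiteness of
$X(\Q)$. Zehavi \cite{Ze}, building on Coates and Kim \cite{CK}, has now
established the inequality unconditionally. It remains to ask whether the
linear conjectures say anything about the section conjecture itself. We will
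show that the most classical of them implies it, granted the following
statement from transcendence theory.

\begin{conj}[Schanuel's conjecture for $q$-adic abelian logarithms]
Let $q$ be a prime, and embed $\Qb$ in $\Qb_q$. Let $H$ be an abelian variety
over $\Qb$, and let $P\in H(\Qb_q)$ lie in no proper algebraic subgroup. Then
$$\trdeg_{\Qb}\Qb(P,\log P)\geq \dim H.$$
\end{conj}

Here the coordinates of $\log P$ are taken in a $\Qb$-basis of $\Lie H$.

\begin{thm}
Assume Conjecture 1. Assume also that, for every finite extension $F'/F$ and
every geometrically connected, geometrically abelian finite \'etale covering
$Y\ra X_{F'}$, the Jacobian of $Y$ has finite Tate--Shafarevich group. Then
every Selmer section of $X$ is geometric.
\end{thm}

The adelic points of Selmer sections are exactly those that survive all
finite \'etale descents \cite[Theorem 2.1]{HS}. We therefore obtain:

\begin{cor}
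Assume Conjecture 1 and the finiteness of Tate--Shafarevich groups of
Jacobians over number fields. Then, for every $X$ and $F$ as above, the
finite descent set of $X$ is $X(F)$, as conjectured by Stoll \cite{St}.
Granting the local theorem of \cite{OAI}, Grothendieck's section conjecture
holds for every such $X$.
\end{cor}

As usual, points at archimedean places are taken up to connected components.
We stress that these results are conditional. We prove neither hypothesis,
and so we do not prove the section conjecture. The content of the theorem is
that two statements about commutative groups suffice for it, with no
restriction on the curve, the field or the Mordell--Weil rank. A proof of the
analogue of Conjecture 1 for tori has just been announced by OpenAI (see the
accounts in \cite{Fe,VP}). We make no use of it.

The unconditional ingredient concerns Chabauty's method. A Selmer section and
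a prime $p$ single out a twist $Y_n\ra X$ of the maximal abelian \'etale
covering of exponent $p^n$. Let $J_n$ be its Jacobian.

\begin{thm}
Let $s$ be a Selmer section. After a finite extension of $F$, there are
infinitely many primes $p$ for which the codimension of the closure of
$J_n(F)$ in $\prod_{v|p}J_n(F_v)$ is unbounded as $n\ra\infty$.
\end{thm}

What we need is a version of this for subvarieties of the Weil restriction of
$X$, which is Proposition 2. The idea is as follows. Locally at $p$, almost
every Brauer class dies in the tower $(Y_n)$, because almost all of its
residue fields are perfectoid. Dually, there are very few norm-compatible
systems of divisor classes. Globally, Poitou--Tate duality and a theorem of
Monsky produce many norm-compatible cohomology classes. Most of them must
then pair non-trivially with local divisors, and this gives linear forms
vanishing on $J_n(F)$. Finiteness of the Tate--Shafarevich group places the
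local points of $s$ in the Chabauty set. Conjecture 1 transports the
codimension from $p$ to all other primes, and confines those points to a
smaller subvariety.

Let us indicate the closest earlier work. Stoll \cite{St} proved the
conclusion on finite descent for curves mapping non-trivially to an abelian
variety with finite Mordell--Weil and Tate--Shafarevich groups. Betts,
Kumpitsch and L\"udtke \cite{BKL} deduced it over $\Q$ from the conjecture
that the Chabauty--Kim locus consists of the rational points. Betts and Stix
\cite{BS} proved that Selmer sections have finitely many local points at each
finite place when $F$ has no CM subfield. Applying Chabauty's method to
coverings goes back at least to Wetherell \cite{We}. Its use on Weil
restrictions is due to Wetherell and Siksek \cite{Si}, and the role of their
subvarieties was analysed by Dogra \cite{Do}. That transcendence should govern
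$p$-adic closures and overdetermined Chabauty sets is an idea found in
Poonen \cite{Po} and Stoll \cite{St}. For tori it was applied to the Skolem
problem in \cite{Sk}. The sources of the other ideas are given where they are
used.

\section{The Brauer group of a descent tower}

Let $p$ be odd and $k=\Q_p$. In this section $X/k$ is a curve of genus at
least two with good reduction, embedded in its Jacobian $J$ by means of a
point of $X(k)$. Put $T=T_pJ$ and $Y_n=[p^n]^{-1}(X)$. Let $f:C\ra X$ be a
non-constant map from a smooth projective curve, and suppose that the curves
$C_n=C\times_XY_n$ are geometrically connected.

Evaluating at closed points and adding invariants gives a pairing
$\langle c,D\rangle\in\Z_p$ between $H^2(C_n,\Z_p(1))$ and divisors on $C_n$.
By Lichtenbaum \cite{Li}, the same rule identifies $\Br(C_n)$ with the dual of
$\Pic(C_n)$. With $\wedge$ denoting pro-$p$ completion, the Kummer sequence
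becomes
\begin{equation}\label{kummer}
0\ra \Pic(C_n)^\wedge\ra H^2(C_n,\Z_p(1))\ra
\Hom(\Pic(C_n)^\wedge,\Z_p)\ra 0 .
\end{equation}
Inverse limits below are taken under corestriction.

\begin{prop}
The $\Z_p$-module $\varprojlim \Pic(C_n)^\wedge$ is finitely generated. If
$\mathcal L\subset\varprojlim H^2(C_n,\Z_p(1))$ is a submodule of infinite
rank, then the rank of the pairing between $\mathcal L$ and the divisors of
degree zero on $C_n$ is unbounded.
\end{prop}

This is a geometric relative of the theorem of Coates and Greenberg \cite{CG}
on universal norms. The passage from a surviving Brauer class to a valuation
is modelled on Pop and Stix \cite{PS}. Perfectoidness of related towers is
studied in \cite{Bl,He}.

\medskip
{\em Proof.} The second assertion follows from the first. Indeed, by
(\ref{kummer}), $\mathcal L$ has image of infinite rank in
$\varprojlim\Hom(\Pic(C_n)^\wedge,\Z_p)$. Finitely many independent elements
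of an inverse limit of torsion-free $\Z_p$-modules are independent at some
finite level. Restriction to degree zero lowers the rank by at most one.

Let $\Sigma$ be the set of closed points of $C$ whose image in $J$ is torsion
of order prime to $p$. It is finite by Raynaud's theorem \cite{Ra}. Each
$z\in\Sigma$ has canonical compatible lifts $(z,f(z)/p^n)\in C_n$, with the
same residue field. By duality, it suffices to show that evaluation at these
lifts gives an injection
$$\varinjlim\Br(C_n)[p^\infty]\ra\bigoplus_{z\in\Sigma}\Q_p/\Z_p .$$

Let $\alpha$ be a non-zero element on the left. For large $n$, consider the
points of the Berkovich space $C_n^{an}$ at whose completed residue field
$\alpha$ is non-zero. This set is non-empty by Lichtenbaum's theorem. It is
closed, since a cohomology class vanishing at a point vanishes near it
\cite[Proposition 4.2.4]{Be}. By compactness there is a compatible system of
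such points $z_n$. Let $\mathcal H$ be the completion of the union of their
completed residue fields. The union is henselian, so $\alpha\neq0$ in
$\Br(\mathcal H)$. We will show that $(z_n)$ is one of the canonical systems.

\smallskip
{\em First case: $\mathcal H$ embeds isometrically in $\C_p$ over $k$.} By the
Ax--Sen--Tate theorem, $\mathcal H$ is the completion of an algebraic
extension $L/k$. Since $\Br(L)[p]\neq0$, there is a finite subextension $L_0$
such that $L/L_0$ has degree prime to $p$.

The group $J(\C_p)$ is the direct sum of its prime-to-$p$ torsion and the
$\Z_p$-module $J^{(p)}(\C_p)$ of points whose reduction has $p$-power order.
For $L_0\subset L'\subset L''\subset L$ finite over $k$, the maps
$[L'':L']^{-1}\mathrm{Tr}_{L''/L'}$ define a retraction
$J^{(p)}(L)\ra J^{(p)}(L')$. It preserves congruence to zero modulo every
power of $p$. Hence it extends to a homomorphism
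$r_{L'}:J^{(p)}(\mathcal H)\ra J^{(p)}(L')$, and $r_{L'}(w)\ra w$ as $L'$
grows. Each $J^{(p)}(L')$ is finitely generated over $\Z_p$. It follows that
$J^{(p)}(\mathcal H)$ has no non-zero infinitely $p$-divisible element.

The images of the $z_n$ in $J(\mathcal H)$ are infinitely $p$-divisible. They
are therefore torsion of order prime to $p$, as required.

\smallskip
{\em Second case: there is no such embedding.} We derive a contradiction. The
system $(z_n)$ is now an absolute value on $E_\infty=\bigcup k(C_n)$. Put
$E=k(C)$, extend the absolute value to an algebraic closure $\bar E$, and let
$\cO_\infty\subset\bar\cO$ be the valuation rings of $E_\infty$ and $\bar E$.
The completion of $\bar E$ contains $\C_p$, and no non-constant element of $E$
lies in $\C_p$.

It is enough to prove that $\Omega_{\bar\cO/\cO_\infty}=0$. For then
$E_\infty$ is deeply ramified, so $\mathcal H$ is perfectoid
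\cite[Proposition 6.6.6]{GR}. By tilting \cite{Sc}, it has $p$-cohomological
dimension at most one, and $\Br(\mathcal H)[p]=0$.

Put $\Omega=\Omega_{\bar\cO/\Z_p}$. The cotangent complex of $\bar\cO$ over
$\bar\Z_p$ vanishes modulo $p$ \cite[Lemma 3.14]{BMS}, so it is unchanged by
inverting $p$. This gives an exact sequence
$$0\ra\bar\cO\otimes_{\bar\Z_p}\Omega_{\bar\Z_p/\Z_p}\ra\Omega\ra
\Omega_{\bar E/\bar k}\ra0.$$
The right term is a line over $\bar E$. By Fontaine \cite{Fo},
$\Omega_{\bar\Z_p/\Z_p}\simeq\bar k/\bar\Z_p$ as a module, so the left term is
isomorphic to $\bar E/\bar\cO$. We must show that the image $\Omega'$ of
$\bar\cO\otimes\Omega_{\cO_\infty/\Z_p}$ is all of $\Omega$.

Regard $J$ as an abelian scheme over $\Z_p$, and let $y_n\in J(\cO_\infty)$ be
the tautological points. For an invariant differential $\omega\neq0$ we have
$y_n^*\omega\in\Omega'$ and $p\,y_{n+1}^*\omega=y_n^*\omega$. Hence $\Omega'$
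maps onto $\Omega_{\bar E/\bar k}$. It remains to find torsion elements of
$\Omega'$ of arbitrarily large order.

Let $\mathcal I\subset\Gal(\bar E/\bar kE)$ be the inertia group. For
$\sigma\in\mathcal I$, the sequence $t(\sigma)=(\sigma y_n-y_n)_n$ lies in the
Tate module $T^0\subset T$ of the formal group. We claim that $t(\sigma)\neq0$
for some $\sigma$.

Choose a non-constant $u\in E$. Then $r=\inf_{a\in\bar k}|u-a|$ is positive,
and factorization gives $|d\psi/du|\leq|\psi|/r$ for $\psi\in\bar k(u)$. A
bounded derivation extends boundedly to the completion and to its finite
extensions. So some non-zero constant multiple $\partial$ of $d/du$ preserves
the valuation ring of $\bar kE$. It then preserves the strict henselization,
which is the valuation ring of $\bar E^{\mathcal I}$. If $\mathcal I$ fixed all
the $y_n$, the non-zero element
$(y_0^*\omega)(\partial)=p^n(y_n^*\omega)(\partial)$ would be divisible by
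every $p^n$ in that ring. This proves the claim.

Fix $\sigma$ with $t=(t_n)=t(\sigma)\neq 0$, and put
$\int_t\omega=(t_n^*\omega)_n\in T_p\Omega_{\bar\Z_p/\Z_p}\simeq\cO_{\C_p}$.
By \cite{Fo}, these periods define the Hodge--Tate projection
$T\otimes\C_p\ra\Lie J\otimes\C_p(1)$. Its kernel on $T$ is crystalline with
Hodge--Tate weights zero, hence unramified. Since $p$ is odd, the formal group
has no torsion over unramified extensions, and so this kernel meets $T^0$
trivially (compare \cite{IMZ}). Thus $\int_t\omega_1\neq0$ for some $\omega_1$.

Choose $\omega_2$ independent of $\omega_1$. Their ratio
$h=\omega_2/\omega_1\in E$ is non-constant, and after scaling $\omega_2$ we
have $|h|\leq1$. The elements
$$\eta_n=y_n^*\omega_2-h\,y_n^*\omega_1\in\Omega'$$
are torsion and satisfy $p\eta_{n+1}=\eta_n$. In the Tate module of $\Omega$,
which is the completion of $\bar\cO$, we have
$$(\sigma\eta_n-\eta_n)_n=\int_t\omega_2-h\int_t\omega_1 .$$
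This is non-zero because $h\notin\C_p$. So some $\eta_n$ is non-zero, and the
orders of the $\eta_n$ are unbounded. $\Box$

\section{Global classes}

We return to a Selmer section $s$ of $X/F$. After a finite extension we may
assume that $F/\Q$ is Galois, that $X$ is embedded in its Jacobian $J$ by means
of a rational point, and that all endomorphisms of $J$ are defined over $F$.
Put
$$\bX=\Res_{F/\Q}X\subset A=\Res_{F/\Q}J .$$
The local points of $s$ form points $x_q\in\bX(\Q_q)$. Writing $\hat T$ for the
full Tate module, $s$ gives a class $\xi\in H^1(F,\hat TJ)=H^1(\Q,\hat TA)$
whose localization at $q$ is the Kummer class of $x_q$.

For a prime $p$, put $T=T_pJ$. The covering $Y_n$ corresponds to the subgroup
generated by $s(G_F)$ and the kernel of $\pi_1(\bar X)\ra T/p^nT$.
Equivalently, it is pulled back from the twist of $[p^n]:J\ra J$ by $\xi$. The
section $s$ is a Selmer section of each $Y_n$. Its local points form compatible
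points $y_{n,q}$ of $\bY_n=\Res_{F/\Q}Y_n$ above $x_q$. Let
$A_n=\Res_{F/\Q}J_n$, and let $\iota:\bY_n\ra A_n$ be the finite map induced by
$y\mapsto(\deg K_{Y_n})y-K_{Y_n}$.

By a {\em place} $\fq$ we mean an embedding $\Qb\ra\Qb_q$. It allows us to ask
whether $x_q$ lies on a given subvariety of $\bX_{\Qb}$. Let
$S_\fq\subset\Lie A_n\otimes\Qb_q$ be the span of $\log A_n(\Q)$. For an
abelian subvariety $B\subset A_{n,\Qb}$, put
$$\kappa_\fq(B)=\dim\,(\Lie B\otimes\Qb_q+S_\fq)/S_\fq .$$

For an irreducible subvariety $Z$ of an abelian variety, $\langle Z\rangle$
denotes the abelian subvariety generated by $Z-Z$. Let $Z\subset\bX_{\Qb}$ be
irreducible and defined over a number field $L$. Its image in
$A_L/\langle Z\rangle$ is a point $z$. Subtracting the Kummer class of $z$ from
the image of $\xi$ gives
$$\xi_Z\in H^1(L,\hat T(A_L/\langle Z\rangle)).$$
We say that $Z$ is {\em aligned} with $s$ if $\xi_Z$ has finite order for some
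such $L$.

For the rest of this section, $Z$ is aligned and of positive dimension, and
$B=\langle Z\rangle$. Choose a smooth projective connected curve $C$, mapping
to a resolution of $Z$, whose Jacobian maps onto $B$. Enlarge $L$ so that it is
Galois over $\Q$ and contains $F$, and so that $C\ra Z$ and all endomorphisms
of $A$ are defined over it.

\begin{lem}
For all large $p$ there is a compatible system of irreducible components $Z_n$
of the preimages of $Z$ in $\bY_{n,\Qb}$, defined over $L$, such that
$Z_n\ra Z$ is a $B[p^n]$-torsor. If $q$ splits completely in $L$ and $x_q\in Z$
at the place $\fq$, then $y_{n,q}\in Z_n$.
\end{lem}

{\em Proof.} Take $p$ so large that the $p$-component of $\xi_Z$ is zero and
$T_p\mathrm{Jac}(C)\ra T_pB$ is onto. Consider the preimages of the coset $Z+B$
in the twisted $p^n$-coverings of $A$. Their compatible systems of geometric
components form a torsor under $T_p(A_L/B)$, whose class is that of $\xi_Z$ up
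to sign. So there is a $G_L$-invariant system. Let $Z_n$ be the preimage of $Z$
in its $n$-th term. This is a $B[p^n]$-torsor over $Z$, whose pullback to $C$
is geometrically connected. The same is then true over the resolution of $Z$,
so $Z_n$ is geometrically irreducible.

The points $y_{n,q}$ determine a system of components fixed by the
decomposition group of $\fq$. That group has no invariants on $T_p(A_L/B)$, so
the two systems coincide. $\Box$

\begin{prop}
For all large $p$ that split completely in $L$, and any place $\fp$ above $p$,
the numbers $\kappa_\fp(\langle\iota Z_n\rangle)$ are unbounded.
\end{prop}

Theorem 2 is the case $Z=\bX$. In the proof we use the affine group
$\bG=T\rtimes\mathrm{GL}(T)$ and its Iwasawa algebra $\Lambda=\Z_p[[\bG]]$.
The affine action on $T$ makes $W_n=\Z_p[T/p^nT]$ and
$\Z_p[[T]]=\varprojlim W_n$ into $\Lambda$-modules.

\begin{lem}
If $\lambda\in\Lambda$ is non-zero, then $\lambda(t-1)\neq0$ for every
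non-trivial translation $t\in\bG$, and $\lambda\,\Z_p[[T]]$ has infinite
$\Z_p$-rank.
\end{lem}

We give its proof after that of the proposition.

\medskip
{\em Proof of Proposition 2.} We have $A_L=\prod_\tau J^\tau$, with $\tau$
running over the embeddings of $F$. Let $B_\tau$ be the identity component of
the kernel of $B\ra J^\tau$. Take $p$ odd and split in $L$, such that Lemma 1
applies and $X$ has good reduction above $p$. We also take $p$ prime to the
numbers of components of the kernels of the maps $B\ra J^\tau$ and
$B_\tau\ra J^{\tau'}$. Each of these maps then induces a surjection onto the
$p$-adic Tate module of its image.

The place $\fp$ matches the $\tau$ with the places $v|p$ of $F$, for which
$F_v=\Q_p$. It makes $C$ a curve over $\Q_p$ with maps $f_v:C\ra X_{F_v}$. Fix
$w$ with $f_w$ non-constant. Among the $v$ with $f_v$ non-constant, let $I$
consist of those with $B_v=B_w$, and $I'$ of the others. For $v\in I'$ we have
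$\dim B_v=\dim B_w$, so the image of $B_w$ in $J_{F_v}$ is non-zero. This
abelian subvariety is defined over $F$, and we call its Tate module
$T_v'\subset T$. Put
$$\tilde C_n=C\times_ZZ_n,\qquad C_n=\tilde C_n/B_w[p^n].$$
For every $v\in I$, the tower $(C_n)$ is the pullback of $(Y_n)$ by $f_v$. It
is a tower of the kind considered in Section 1, with base point $x_v$.

\smallskip
{\em Step 1: a restriction map.} Let $S$ consist of the bad places and those
above $p\infty$, and let $G_S$ be the Galois group of the maximal extension of
$F$ unramified outside $S$. Let $\Pi$ be the maximal pro-$p$ quotient of
$\pi_1(\bar X)$. Since $s$ is a Selmer section, its action on $\Pi$ factors
through $G_S$. Thus $\cG=\Pi\rtimes G_S$ is a quotient of $\pi_1(X)$. It acts on
the fibre $T$ of the tower $(Y_n)$ through a closed subgroup $G\subset\bG$.

For $v\in I$, the map $f_v$ gives $\pi_1(C)\ra\cG$, and so a homomorphism
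$\rho_v:\pi_1(C)\ra\bG$. The isomorphism between the pullbacks of the tower by
$f_v$ and by $f_w$ is affine on fibres, because it is equivariant for
$T_pB/T_pB_w$. So $a_v\rho_va_v^{-1}=\rho_w$ for some $a_v\in\bG$. For every
continuous $\bG$-module $W$, free of finite rank over $\Z_p$, we obtain
$$R_W=\sum_{v\in I}a_vf_v^*:\ H^2(\cG,W(1))\ra H^2(\pi_1(C),W(1)),$$
where $\pi_1(C)$ acts through $\rho_w$. For $W=W_n$, the source consists of
classes on $Y_n$, the target is $H^2(C_n,\Z_p(1))$, and $R_W$ is the sum of the
pullbacks.

\smallskip
{\em Step 2: regular representations.} Let $\bG_m$ be the congruence subgroup
of level $p^m$, and take $W=\Z_p[\bG/\bG_m]$. We claim that
\begin{equation}\label{rank}
\rk R_W\geq(g-1)[\bG:\bG_m].
\end{equation}
The set $\bG/\bG_m$ defines an \'etale covering $U\ra X$, possibly
disconnected, whose pullbacks by the $f_v$ with $v\in I$ are identified with a
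single covering $U_C\ra C$. Put $V=V_p\Pic^0_U$. Both $G_S$ and $G_{\Q_p}$ have
$p$-cohomological dimension at most two. By the Hochschild--Serre spectral
sequence, it is thus enough to bound the rank of
\begin{equation}\label{h1}
\sum_{v\in I}f_v^*:H^1(G_S,V)\ra H^1(\Q_p,V_p\Pic^0_{U_C}).
\end{equation}

The principal polarization gives $V\simeq V^*(1)$, and $H^1(F_v,V)=0$ for
$v\nmid p$. By Poitou--Tate duality, the image $\mathcal E$ of $H^1(G_S,V)$ in
$\bigoplus_{v|p}H^1(F_v,V)$ is therefore its own orthogonal complement.

Let $B'$ be the image of $\Pic^0_{U_C}$ in $\prod_{v\in I}\Pic^0_{U,F_v}$ under
push-forward. The transpose of $\sum f_v^*$ has image
$\mathcal D=H^1(\Q_p,V_pB')$, of dimension $2\dim B'$. A polarization restricts
to a polarization, so the Tate pairing is non-degenerate on $\mathcal D$. The
isotropic subspace $\mathcal D\cap\mathcal E$ thus has dimension at most
$\dim B'$. Hence the rank of (\ref{h1}) is
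$$\dim\mathcal D-\dim(\mathcal D\cap\mathcal E)\geq\dim B'
\geq\dim\Pic^0_U\geq(g-1)[\bG:\bG_m].$$

\smallskip
{\em Step 3: norm-compatible classes.} The groups $\cG$ and $\pi_1(C)$ have
finite $p$-cohomological dimension, and finite cohomology on finite $p$-primary
modules. By \cite[Proposition 1.6.5]{FK}, the complexes
$$R\Gamma(\cG,\Z_p[[G]](1)),\qquad R\Gamma(\pi_1(C),\Lambda(1))$$
are represented by bounded complexes $M^\bullet$ and $N^\bullet$ of finitely
generated projective right modules, over $\Z_p[[G]]$ and $\Lambda$
respectively, and their formation commutes with change of coefficients. The
formula of Step 1 defines a chain map
$R:M^\bullet\otimes_{\Z_p[[G]]}\Lambda\ra N^\bullet$ inducing all the $R_W$.

The ring $\Lambda_1=\Z_p[[\bG_1]]$ is a noetherian local domain. Let $Q$ be its
skew field of fractions. By a theorem of Harris (\cite{Ha}; see also
\cite{BLLS}), the rank over $Q$ of a matrix over $\Lambda_1$ is the limit of
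its ranks on $\Q_p[\bG_1/\bG_m]$ divided by $[\bG_1:\bG_m]$. Over any skew
field, the rank of a chain map $R$ on $H^2$ is
$$\rk\big((a,b)\mapsto(da,\,Ra+db)\big)-\rk(a\mapsto da)-\rk(b\mapsto db),$$
with $a$ of degree two in the source and $b$ of degree one in the target. So
(\ref{rank}) shows that $H^2(R)\otimes_{\Lambda_1}Q\neq0$.

Some $2$-cocycle therefore has an image in $N^2/dN^1$ which is not
$\Lambda_1$-torsion. There is a $\Lambda_1$-linear form $\phi_1$ on $N^2/dN^1$,
with values in $\Lambda_1$, that does not kill this image. Nor does the
$\Lambda$-linear form
$$\phi:N^2/dN^1\ra\Lambda,\qquad
\phi(b)=\sum_{\gamma\in\bG_1\backslash\bG}\phi_1(b\gamma^{-1})\gamma .$$
Since $\Lambda$ is flat over $\Z_p[[G]]$, the cocycles of $M^2\otimes\Lambda$
are generated by those of $M^2$. So there is a cocycle $c\in M^2$ with
$\lambda=\phi(Rc)\neq0$.

For $\mu=(\mu_n)\in\Z_p[[T]]$, put
$$c_n(\mu)=[c\otimes\mu_n]\in H^2(\cG,W_n(1)).$$
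These classes are compatible under corestriction. The form $\phi$ induces maps
$H^2(C_n,\Z_p(1))\ra W_n$ sending $Rc_n(\mu)$ to $\lambda\mu_n$.

Choose non-trivial $t_0\in T$ and $t_v\in T_v'$ for $v\in I'$, and put
$\theta=(t_0-1)\prod_{v\in I'}(t_v-1)$. From now on $\mu$ ranges over
$\theta\,\Z_p[[T]]$. By Lemma 2, $\lambda\theta\,\Z_p[[T]]$ has infinite rank.
The systems $(Rc_n(\mu))_n$ thus form a module of infinite rank. By
Proposition 1, the pairing
\begin{equation}\label{pair}
(\mu,D)\mapsto\langle Rc_n(\mu),D\rangle,\qquad D\in\mathrm{Div}^0(C_n),
\end{equation}
has unbounded rank.

\smallskip
{\em Step 4: reciprocity.} The group $G$ preserves each $T_v'$. By the choice
of $\theta$, the class $c_n(\mu)$ has zero corestriction to $X$, and to
$Y_n/T_v'$ for $v\in I'$. The first fact shows that it vanishes on $\bar Y_n$,
so it defines a class in $H^1(G_S,V_pJ_n)$. The sum of its local Tate pairings
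at the places above $p$ is a linear form $\ell_\mu$ on
$$\bigoplus_{v|p}J_n(F_v)^\wedge\otimes\Q_p=\Lie A_n\otimes\Q_p .$$
By reciprocity, $\ell_\mu$ vanishes on $S_\fp$. On a tuple $(D_v)$ of divisors
of degree zero, its value is $\sum_v\langle c_n(\mu),D_v\rangle$, up to a
universal sign.

Let $D\in\mathrm{Div}^0(C_n)$. Pull it back to $\tilde C_n$, and let $D_v$ be
the push-forward to $Y_{n,F_v}$. The class of $(D_v)$ lies in
$\langle\iota Z_n\rangle$. If $f_v$ is constant, then $D_v=0$. If $v\in I'$,
then $D_v$ is invariant under $T_v'$. It is thus pulled back from $Y_n/T_v'$,
and pairs trivially with $c_n(\mu)$. Only $I$ contributes, and
$$\ell_\mu((D_v))=\pm\deg(\tilde C_n/C_n)\,\langle Rc_n(\mu),D\rangle .$$
It follows that $\kappa_\fp(\langle\iota Z_n\rangle)$ is at least the rank of
(\ref{pair}). $\Box$

\medskip
{\em Proof of Lemma 2.} A $\Z_p$-valued measure invariant under right
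translation by a subgroup isomorphic to $\Z_p$ has all its values divisible by
every power of $p$. This gives the first assertion.

Next we show that $\Lambda$ acts faithfully on $\Z_p[[T]]$. Regard
$\lambda\neq0$ as a measure on the {\em additive} group $\End(T)\oplus T$, of
which $\bG$ is a compact open subset. By Monsky's theorem on the zeros of a
power series at $p$-power roots of unity \cite[Theorem 2.6]{Mon}, there are
finitely many non-zero elements $(m_i,e_i)$ of this group such that every
character $\chi$ of finite order with $\int\chi\,d\lambda=0$ is trivial on one
of them. Choose $u\in T$ with all $m_iu+e_i\neq0$. Choose a character $\psi$ of
$T$, of finite order, which is non-trivial on each of these vectors. Then
$$\int\psi(mu+e)\,d\lambda(m,e)\neq0 .$$
This is the integral of $\psi$ against $\lambda\delta_u$, so
$\lambda\delta_u\neq0$.

Finally, suppose that $\lambda\Z_p[[T]]$ has finite rank. Let $\mathfrak a_n$
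be the kernel of $\Z_p[[T]]\ra W_n$. The submodules
$\mathfrak a_n\cap\lambda\Z_p[[T]]$ of $\lambda\Z_p[[T]]$ are saturated and
decrease to zero, so they vanish for large $n$. Since
$\lambda\mathfrak a_n\subset\mathfrak a_n$, we get $\lambda\mathfrak a_n=0$.
Then $\lambda(t-1)$ acts as zero for every $t\in p^nT$, which contradicts the
two facts just proved. $\Box$

\section{Comments I}

We now bring in the two conjectures and prove Theorem 1. The argument ends with
the following consequence of a theorem of Stoll.

\begin{lem}
If a finite subscheme of $X$ contains $x_v$ for every finite place $v$, then
$s$ is geometric.
\end{lem}

{\em Proof.} On a curve of positive genus, an adelic point that survives all
finite abelian descents and lies on a finite subscheme at a set of places of
density one is a rational point \cite[Theorem 8.2]{St}. Apply this to each
covering of $X$ defined by an open subgroup containing $s(G_F)$. We obtain a
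compatible system of rational points on all these coverings. Hence $s(G_F)$ is
a decomposition group of a point of $X(F)$. $\Box$

\medskip
In particular, it is enough to prove Theorem 1 after the finite extension made
in Section 2.

Let $A'$ be an abelian variety over $\Qb$ and $P=(P_1,\ldots,P_r)\in A'(\Qb)^r$.
Define $S_\fq$ and $\kappa_\fq$ as before, using the span of the $\log P_i$.
Let $\Xi\subset A'(\Qb)$ be the group of points having a non-zero multiple in
$\sum\End(A')P_i$. It has finite rank.

\begin{lem}
Assume Conjecture 1.

(1) The function $\kappa=\kappa_\fq$ does not depend on $\fq$.

(2) Let $y\in A'(\Qb_q)$ satisfy $\log y\in S_\fq$, and let $W$ be its Zariski
closure over $\Qb$. There is an abelian subvariety $B\supset\langle W\rangle$
with $\kappa(B)\leq\dim W$ and $y\in B(\Qb_q)+\Xi$.

(3) Let $V\subset A'$ be irreducible, with $\kappa(\langle V\rangle)>2\dim V$.
There is a proper closed subset of $V$, independent of $\fq$, which contains
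every $y\in V(\Qb_q)$ with $\log y\in S_\fq$.
\end{lem}

{\em Proof.} After replacing $P$ by a multiple, the smallest algebraic subgroup
$H\subset A'^r$ containing it is connected.

(1) By Conjecture 1, $\log P$ is a generic point of $\Lie H$ over $\Qb$ at every
place. The number $\kappa_\fq(B)$ is a difference of ranks of two matrices whose
entries are polynomials in $\log P$ over $\Qb$.

(2) Choose $m\geq1$ such that the smallest algebraic subgroup $H'$ containing
$m(P,y)$ is connected. It is defined over $\Qb$ and projects onto $H$. Let $B$
be the identity component of the kernel. Since $H'$ contains $\{mP\}\times mW$,
we have $\langle W\rangle\subset B$. The image of $H'$ in $H\times A'/B$ is
finite over $H$, so Poincar\'e reducibility gives $y\in B(\Qb_q)+\Xi$.

The vectors $e\in S_\fq$ with $(\log P,e)\in\Lie H'$ form an affine space
containing $\log y$. It is defined over $\Qb(\log P)$ and has dimension
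$\dim B-\kappa(B)$. Conjecture 1 for $H'$ now gives
$$\dim H+\dim B\leq\trdeg_{\Qb}\Qb(\log P,y,\log y)
\leq\dim H+\dim W+\dim B-\kappa(B).$$

(3) We use the weak form of the Zilber--Pink conjecture, which is a theorem
(R\'emond; see \cite[Proposition 6.1]{HP}). It provides a finite set
$\mathcal B$ of abelian subvarieties such that each irreducible $W\subset V$
lies in an irreducible $W'\subset V$ with $\langle W'\rangle\in\mathcal B$ and
$$\dim\langle W'\rangle-\dim W'\leq\dim\langle W\rangle-\dim W .$$
Apply this to the closure $W$ of $y$, and put $B'=\langle W'\rangle$. By (2),
$$\kappa(B')\leq\kappa(\langle W\rangle)+\dim B'-\dim\langle W\rangle
\leq\dim W'\leq\dim V.$$
Let $B''\supset B'$ be the largest abelian subvariety with
$\kappa(B'')=\kappa(B')$. By (1), it depends only on $B'$.

The image of $y$ in $A'/B'$ is algebraic. Part (2), applied to this quotient
and the images of the $P_i$, shows that the image of $y$ in $A'/B''$ lies in a
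group of finite rank depending only on $B'$. The image of $V$ in $A'/B''$ is not
a translate of an abelian subvariety, since otherwise
$\kappa(\langle V\rangle)\leq\kappa(B'')+\dim V\leq2\dim V$. By the
Mordell--Lang theorem \cite{Fa,Hi}, it meets that group in a set which is not
Zariski dense. So $y$ lies in a proper closed subset of $V$ depending only on
$B'$, and there are finitely many $B'$. $\Box$

\medskip
{\em Proof of Theorem 1.} For a closed subset $Z\subset\bX_{\Qb}$, let
$\Phi(Z)$ be the set of $\sigma\in G_\Q$ with the following property: for every
finite Galois extension $E/\Q$, there are infinitely many primes $q$ having a
place $\fq$ at which $x_q\in Z$ and whose Frobenius on $E$ is $\sigma|_E$. The
set $\Phi(Z)$ is closed, and $\Phi(Z\cup Z')=\Phi(Z)\cup\Phi(Z')$. By
Chebotarev's theorem, $\Phi(\bX)=G_\Q$.

Give $\Theta=\Gal(\Qb/\Q(A_{tors}))$ its Haar measure. Call $Z$ {\em thick} if
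$\Phi(Z)\cap\Theta\cap G_L$ has positive measure for every number field $L$.
Then $\bX$ is thick and the empty set is not. If $Z\cup Z'$ is thick, so is one
of $Z$ and $Z'$. Let $Z$ be a minimal thick closed subset. It is irreducible.

We claim that $Z$ is aligned with $s$. Let it be defined over a Galois extension
$L/\Q$. On $\Theta_L=\Theta\cap G_L$, the class $\xi_Z$ is a continuous
homomorphism. If $q$ splits in $L$ and $x_q\in Z$ at $\fq$, then $\xi_Z$ is
trivial on the decomposition group of $\fq$. If moreover the Frobenius acts
trivially on $A[m]$, then any cocycle representing $\xi_Z$ modulo $m$ vanishes
on it. Letting $E$ and $m$ grow, we see that $\xi_Z$ vanishes on
$\Phi(Z)\cap\Theta_L$. Its kernel on $\Theta_L$ has positive measure, so is
open. The target is torsion-free, and therefore $\xi_Z|_{\Theta_L}=0$.

Thus $\xi_Z$ is inflated from $\Gal(L(A_{tors})/L)$. By a theorem of Serre
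\cite[Th\'eor\`eme 3]{Wi}, there is an $e\geq1$ such that this group contains
the homothety $a^e$ for every $a\in\hat\Z^\times$. Such an element is central,
so $a^e-1$ kills $\xi_Z$. Taking $a=2$ at the odd primes and $a=3$ at the prime
$2$, we find that $(2^e-1)(3^e-1)\xi_Z=0$. This proves the claim.

Suppose that $\dim Z>0$, and enlarge $L$ as in Section 2. By Proposition 2 and
Lemma 4(1), there are $p$ and $n$ with
$$\kappa(\langle\iota Z_n\rangle)>2\dim Z,$$
where $\kappa$ is formed with generators of $A_n(\Q)$. For each prime $q$, the
image of $s$ under $\iota$ is a class in $H^1(F,T_qJ_n)$ which is everywhere
locally a Kummer class. The Tate--Shafarevich group of $J_n$ is finite, so this
class lies in $J_n(F)\otimes\Z_q$. Localizing above $q$ gives
$$\log\iota(y_{n,q})\in S_\fq .$$

If $q$ splits in $L$ and $x_q\in Z$ at $\fq$, then $y_{n,q}\in Z_n$ by Lemma 1.
By Lemma 4(3), all these points lie in one proper closed subset of $Z_n$. As
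$Z_n$ is irreducible and finite over $Z$, the image of that subset is a proper
closed subset $Z'\subset Z$. We have $\Phi(Z')\supset\Phi(Z)\cap G_L$. So $Z'$
is thick, contrary to the minimality of $Z$.

Hence $Z$ is a point $z$, and $m\xi_Z=0$ for some $m\geq1$. The Kummer map of an
abelian variety over a finite extension of $\Q_q$ is injective. It follows that
$m(x_q-z)=0$ at every place $\fq$. The points $x_v$ thus lie on a finite
subscheme of $X$, and Lemma 3 completes the proof. $\Box$

\section{Comments II}

For a given section, the proof uses the Tate--Shafarevich group of a single
Jacobian. It uses it one prime at a time, and finitely many primes may be
ignored. We have therefore shown slightly more than was stated.

\begin{obs}
Assume Conjecture 1. If some Selmer section of $X$ is not geometric, then a
geometrically abelian \'etale covering of $X$, over a finite extension of $F$,
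has a Jacobian whose Tate--Shafarevich group contains $\Q_q/\Z_q$ for infinitely
many primes $q$.
\end{obs}

Conjecture 1 enters in two ways. For algebraic points, it allows a codimension
found at one prime to be used at all the others. For a local point of $s$, whose
coordinates may be transcendental, it says that an overdetermined system of
abelian integrals vanishes only for an algebraic reason. The known linear
independence theorems for logarithms do not replace it, because the coefficients
expressing $\log y$ in terms of the $\log P_i$ are arbitrary $q$-adic numbers.

The proof also relies on the Mordell--Lang theorem, so it does not bear on the
hope of deriving Faltings' theorem from the section conjecture. Finally, the
implication asked for at the end of \cite{Kim} runs from the section conjecture
to its linear counterparts. Ours runs the other way, and leaves that question
open.

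\end{document}
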